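\documentclass[english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=\textnormal{(\alph*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
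\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Diffusive Motion of an Impurity Particle in a Fermi Gas at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quantum particle in three dimensions which interacts through a pair potential with an ideal Fermi gas at positive temperature. We prove that, in the thermodynamic limit, its mean square displacement in equilibrium lies between two positive multiples of $t$ for all large times $t$. Coupling, mass, density and temperature are arbitrary and fixed, and no scaling limit is taken. The kinetic energy of the particle is assumed to have bounded group velocity, as in the relativistic case, but the bound may be arbitrarily large. As a consequence, the mobility of the particle is bounded away from zero and infinity at low frequencies.
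\end{abstract}

\tableofcontents

\section{Introduction}

A particle immersed in a gas at positive temperature is expected to forget its velocity and to travel a distance of order $\sqrt t$ in time $t$. For an impurity in a Fermi gas this is the basic statement about polaron transport: the mobility is neither infinite nor zero. The rigorous theory of this system has concentrated on high densities and bounded times. In a dense two-dimensional gas the impurity moves freely \cite{JMPP}. In three dimensions, Hoang and Pickl \cite{HP} treated couplings of order one and derived a Fr\"ohlich-type Hamiltonian for times of the order of the inverse Fermi momentum. On that time scale the impurity acquires a cloud of excitations, but its kinetic energy plays no role yet.

In this article we study the motion of the impurity for arbitrarily long times. We show that its position $y(t)$ satisfies
\begin{equation}\label{eq:intro}
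c_0\,t\le\big\langle|y(t)-y(0)|^2\big\rangle\le C\,t\qquad\text{for all }t\ge t_0
\end{equation}
in the Gibbs state of the interacting system, once the volume has been sent to infinity. No parameter of the model is assumed to be small or large.

The closest earlier results are those of De Roeck and Fr\"ohlich \cite{DF} and of De Roeck and Kupiainen \cite{DK}. They prove a central limit theorem for a quantum particle coupled linearly to a thermal Bose field. Their conclusion is more precise than \eqref{eq:intro}, but their method is perturbative. The particle lives on a lattice and carries an internal degree of freedom, the coupling $\lambda$ is small, and the mass is of order $\lambda^{-2}$. Removing the assumption of large mass is singled out as a difficult problem in \cite{DK}. Other derivations of quantum diffusion use exactly solvable quadratic models \cite{CL}, independent reservoirs at each site \cite{DFP}, or a scaling limit \cite{ESY}. For a classical particle in an ideal gas, Brownian motion was derived in the limit of large mass in \cite{DGL}, and two-sided bounds at fixed mass were obtained in one dimension in \cite{SS,ST}.

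Our proof does not expand around a Markov process. For the upper bound, we reconstruct the position of the impurity from the fast fermions which scatter off it. For the lower bound, we use that a moving gas drags the impurity along.

\subsection{The microscopic model}

The fermions are spinless, have unit mass, and live on the torus $\Lambda\coloneqq\R^3/L\Z^3$. Let $\mathcal F$ be their Fock space. To keep track of the distance it travels, we let the impurity move in $\R^3$ through the periodic repetition of the gas. The Hamiltonian on $L^2(\R^3,\dd y)\otimes\mathcal F$ is
\begin{equation}\label{eq:H}
H\coloneqq E(p)+\sum_i\big(-\tfrac12\Delta_{x_i}-\mu\big)+\lambda\sum_iV(x_i-y),\qquad p\coloneqq-i\nabla_y .
\end{equation}
Here and below, rapidly decaying functions on $\R^3$ are identified with their periodizations.

\begin{ass}\label{ass}
The potential $V$ is a real Schwartz function and $\lambda V\neq0$. The kinetic energy $E$ is real and smooth, $\liminf_{|p|\to\infty}E(p)/|p|>0$, and
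\[
|\nabla E|\le c,\qquad \partial_i\partial_jE(p)=\int e^{ix\cdot p}\,\mathsf m_{ij}(\dd x)
\]
for some $c<\infty$ and complex measures $\mathsf m_{ij}$ all of whose absolute moments are finite.
\end{ass}

The relativistic energy $E(p)=\sqrt{M^2c^4+c^2p^2}$ is admissible for all $M,c>0$, by its representation through a Bessel kernel \cite[Section 7.12]{LL}. So is $E(p)=\sum_j\varepsilon(p_j)$ with $\varepsilon$ even and $0\le\varepsilon''\in C_c^\infty$, $\varepsilon''\ne0$. Hence $E$ may coincide with $p^2/2M$ on any given bounded set.

An operator is called \emph{periodic} if it commutes with the shifts $y\mapsto y+Ln$, $n\in\Z^3$. For periodic operators, $\Tr$ denotes the trace per period cell. It equals the usual trace on $L^2(\Lambda)\otimes\mathcal F$, averaged over the Bloch boundary conditions of the impurity. The Gibbs state at inverse temperature $\beta\in(0,\infty)$ is
\[
\omega(A)\coloneqq\Tr\rho A,\qquad\rho\coloneqq e^{-\beta H}/\Tr e^{-\beta H}.
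\]
We write $A(t)=\tau_t(A)\coloneqq e^{itH}Ae^{-itH}$. The velocity and the displacement of the impurity are the bounded periodic operators
\[
v\coloneqq\nabla E(p),\qquad D_t\coloneqq y(t)-y(0)=\int_0^tv(s)\,\dd s .
\]

\subsection{Relevant parameters and time scales}

\begin{itemize}
\item The coupling $\lambda\neq0$, the chemical potential $\mu$, the temperature and the mass are arbitrary. The potential may have either sign and may bind fermions.
\item The speed limit $c$ is unrelated to the speeds in the gas. The impurity can overtake fermions, and it can meet the same fermion arbitrarily often.
\item Time is sent to infinity after the volume, with everything else fixed. Our bounds hold for all limit points as $L\to\infty$.
\item The proof does require $c<\infty$ and $\beta<\infty$. It therefore does not cover the kinetic energy $p^2/2M$ at all momenta, nor the filled Fermi ball, which are the setting of \cite{HP}. We also do not prove that $\omega(|D_t|^2)/t$ converges, or a central limit theorem.
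\end{itemize}

\section{Preliminaries}

From now on $\lambda$ is absorbed into $V$. Constants may depend on $E,V,\beta,\mu$ and on indices such as $m,N,q$, but not on $L$ or on times. We put $\jb r\coloneqq1+|r|$ and write $O(r^{-\infty})$ for a quantity of norm at most $C_N\jb r^{-N}$ for every $N$. On $\Lambda$ we use the torus distance. For $\Omega\subset\Lambda$ let
\[
w_\Omega\coloneqq1+\dist(y,\Omega),\qquad w\coloneqq w_{\{0\}}.
\]
The identity $\|A\|^2=\|AA^*\|$ gives the interpolation bound
\begin{equation}\label{eq:interp}
\|Aw^j\|^2\le\|Aw^{j-i}\|\,\|Aw^{j+i}\|.
\end{equation}

\paragraph*{Translations and the KMS condition}
Let $P$ be the total momentum and $\Theta_z(A)\coloneqq e^{-iz\cdot P}Ae^{iz\cdot P}$. An operator fixed by all $\Theta_z$ is called \emph{invariant}. We write $\|A\|_\omega^2\coloneqq\omega(A^*A)$ and $\|A\|_q^q\coloneqq\Tr|A|^q$. Averaging $w^{-4}$ over translations shows, for invariant $Z$ and periodic $A$, that
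\begin{equation}\label{eq:mass}
L^{3}\|Z\rho^{1/2}w^{-2}\|_2^2\le C\|Z\|_\omega^2,\qquad L^3|\omega(A)|\le C\|w^2Aw^2\|.
\end{equation}
If $t\mapsto\tau_t(A)$ extends analytically to a suitable strip, we put $\sigma^\theta(A)\coloneqq\tau_{i\beta\theta}(A)$ and $\sigma\coloneqq\sigma^1$. Then $\rho^\theta A=\sigma^\theta(A)\rho^\theta$ for $\theta\ge0$. For analytic $A$ and $b$, cyclicity of the trace yields
\begin{equation}\label{eq:kms}
\omega\big(A[b,X]B\big)=\omega\big(X\,\delta(b;B\sigma(A))\big),\qquad\text{where}\quad\delta(b;G)\coloneqq G\sigma(b)-bG .
\end{equation}

\paragraph*{Fermionic fields}
Let $h\coloneqq-\frac12\Delta-\mu$, $V_y\coloneqq V(\cdot-y)$ and $g_s\coloneqq e^{-ish}g$. With the annihilation operators $a(g)$ we define
\begin{equation}\label{eq:eom}
a_s(g)\coloneqq\tau_s\big(a(g_s)\big),\qquad J_s(g)\coloneqq\tau_s\big(a(V_yg_s)\big),\qquad\text{so that}\quad\partial_sa_s(g)=-iJ_s(g).
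\end{equation}
Integrating \eqref{eq:eom} twice and using the anticommutation relations at equal times gives
\begin{equation}\label{eq:born}
\{a_t(g),a_{t'}(g')^*\}=\langle g,g'\rangle-i\int_{t'}^t\!\tau_s\big(\langle g_s,V_yg'_s\rangle\big)\dd s-\int_{t'}^t\!\dd s\int_{t'}^s\!\dd s'\,\{J_s(g),J_{s'}(g')^*\}.
\end{equation}
Let $\varphi$ be the standard Gaussian density. For $s\in\mathbb C$ we denote by $\alpha_s(g)$, $\cJ_s(g)$ and $\bar y(s)$ the integrals of $a_r(g)$, $J_r(g)$ and $y(r)$ against $\varphi(r-s)\,\dd r$. Then
\begin{equation}\label{eq:analytic}
\partial_s\alpha_s(g)=-i\cJ_s(g),\qquad\tau_\zeta\alpha_s(g)=\alpha_{s+\zeta}(e^{i\bar\zeta h}g),\qquad\tau_\zeta\cJ_s(g)=\cJ_{s+\zeta}(e^{i\bar\zeta h}g)
\end{equation}
for all $\zeta\in\mathbb C$ for which $e^{i\bar\zeta h}g$ is a Schwartz function.

\paragraph*{Propagation of the impurity}
A family of operators $B$ is \emph{concentrated on} $\Omega$ if $\|w_\Omega^NBw_\Omega^N\|\le C_N$ for all $N$. It is \emph{localized} if it is concentrated on $\{0\}$. We also put
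\[
\|A\|_{m,m'}\coloneqq\|w^mAw^{-m'}\|+\|w^mA^*w^{-m'}\|.
\]
The following consequences of the speed limit are proved in Appendix~\ref{app}.

\begin{lem}[Finite propagation speed]\label{lem:prop}\leavevmode
\begin{enumerate}
\item $\|[E(p),F(y)]\|\le C\|F\|_{C^2}$ and $\|w^mv_jw^{-m}\|\le C_m$.
\item If $\dist(\Omega,\Omega')\ge r\ge8c|t|$, then $\|w_\Omega^{-N}e^{itH}w_{\Omega'}^{-N}\|\le C_N\jb r^{-N}$.
\item $\|w^me^{itH}w^{-m}\|\le C_m\jb{ct}^{|m|}$.
\item If $B$ is concentrated on a subset of $\{r\le|x|\le36r\}$ and $r\ge8c|t|$, then $\|\tau_t(B)\|_{m,m'}\le C\jb r^{2m-m'}$ for $m'\ge m\ge0$.
\end{enumerate}
\end{lem}

\section{Main results}

\subsection{The impurity is not faster than diffusive}

\begin{thm}[Upper bound]\label{thm:upper}
Let Assumption~\ref{ass} hold, and let $\beta>0$ and $\mu\in\R$. There are $C,L_0<\infty$ such that for all $L\ge L_0$ and $0\le t\le L^{1/5}$
\[
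\omega\big(|D_t|^2\big)\le Ct .
\]
\end{thm}

\begin{rem}
The proof rests on the following observation. A fermion much faster than $c$ meets the impurity only once. Its outgoing field therefore commutes with later observables of the impurity, and its incoming field with earlier ones. By \eqref{eq:kms}, $\delta(b;G)$ is then orthogonal to the future if $b$ is outgoing, and to the past if $b$ is incoming.

For fast fermions the Born approximation is accurate at any coupling, so their scattering reveals where the impurity is. We use this to build, from these fields alone, a substitute for the position which is exactly covariant under translations. Its error is bounded and does not accumulate in time. The Leibniz rule then splits $D_t$ into two sums of almost orthogonal increments.

The use of fast probes is borrowed from inverse scattering theory \cite{EW}. The splitting is an analogue of the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}.
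\end{rem}

\subsection{The impurity is not slower than diffusive}

\begin{thm}[Lower bound]\label{thm:lower}
Under the assumptions of Theorem~\ref{thm:upper}, there are $c_0>0$ and $t_0<\infty$ such that for all $t\ge t_0$ and all unit vectors $\nn$
\[
\liminf_{L\to\infty}\ \omega\big((\nn\cdot D_t)^2\big)\ge c_0t .
\]
\end{thm}

\begin{rem}
The starting point is the sum rule $\omega((\nn\cdot D_t)(\nn\cdot P))=t/\beta$. The Cauchy--Schwarz inequality cannot be applied directly, because $P$ has variance of order $L^3$. We replace $P$ by an operator of variance $O(t)$, which accounts only for the fermions scattered up to time $t$. This is an argument of Cram\'er--Rao type. It involves fermions of all speeds, so that recollisions have to be controlled. They are controlled by a version of the upper bound for higher moments.
\end{rem}

The Green--Kubo mobility in direction $\nn$, regularized at the rate $\eta>0$, is
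\[
\mathcal M_L(\eta)\coloneqq\beta\int_0^\infty e^{-\eta t}\operatorname{Re}\omega\big((\nn\cdot v(t))(\nn\cdot v)\big)\,\dd t .
\]
Let $\omega^0$ be the Gibbs state for $\lambda=0$, in which impurity and gas are uncorrelated.

\begin{cor}\label{cor}
Under the assumptions of Theorem~\ref{thm:upper}, there is $C<\infty$ with the following properties.
\begin{enumerate}
\item For $0<\eta\le1$, every limit point of $\mathcal M_L(\eta)$ as $L\to\infty$ lies in $[C^{-1},C]$. In particular, the Drude weight vanishes.
\item If the interacting system is started in $\omega^0$, then for $R\ge2$, $L\ge L_0$ and $0<t\le L^{1/5}$ the probability of $|D_t|>R\sqrt t$ is at most $C/\log R$.
\end{enumerate}
\end{cor}

\section{Proof of Theorem~\ref{thm:upper}}

\paragraph*{Fast probes}
Choose $k_0\neq0$ with $\hat V(k_0)\ne0$, a unit vector $e\perp k_0$, and $g^0\neq0$ with $\hat g^0\in C_c^\infty(\{|k|<|k_0|/8\})$. For a parameter $K\ge100c+4|k_0|$ put
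\[
g^-\coloneqq e^{iKe\cdot x}g^0,\qquad g^+\coloneqq e^{ik_0\cdot x}g^- .
\]
Their momenta lie in the balls $\cG^-$ and $\cG^+$ of radius $|k_0|/8$ around $Ke$ and $Ke+k_0$. These balls are disjoint and contained in $\{K/2\le|k|\le2K\}$. In this section $L$ is large depending on $K$, and constants may depend on $K$ unless we say otherwise. Let $\ell\coloneqq L^{1/2}$. By non-stationary phase,
\begin{equation}\label{eq:packet}
|g^\pm_s(y)|+\|V_yg_s^\pm\|_{L^2(\Lambda)}\le C_N\jb{\dist(y,s\cG^\pm)}^{-N}\qquad\text{for }|s|\le3\ell .
\end{equation}
By Galilean invariance, $C_N$ does not depend on $K$. We define the outgoing field, the incoming field and the scattering amplitude by
\[
a^\pm\coloneqq\alpha_{\pm\ell}(g^\pm),\qquad T\coloneqq\{a^+,(a^-)^*\}.
\]
The Gaussian tails $|r\mp\ell|\ge\ell/2$ contribute $O(L^{-\infty})$, also after multiplication by powers of $w\le CL$. We drop such terms without further mention.

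Given $\kappa<1/12$, a \emph{remote field} is one of the operators
\[
b^\pm_{s,z}\coloneqq\tau_{\mp s}\Theta_z(a^\pm),\qquad0\le s\le\kappa L^{1/4},\quad|z|\le\kappa Ks,
\]
or its adjoint. For families of operators we write $A=\cO(\epsilon)$ if for every $m$ there is $m'$ with $\|A\|_{m,m'}\le C_m\epsilon$. Note that $\cO(\epsilon)\cO(\epsilon')=\cO(\epsilon\epsilon')$. The symbol $\cO(s^{-\infty})$ means $\cO(\jb s^{-N})$ for every $N$.

\begin{defn}
Let $A$ be an $L$-dependent operator which is even or odd in the fermion fields. We write $A\in\fT$ if $A=\cO(1)$ and if, for every $\kappa<1/12$, the graded commutator of $A$ with each remote field is $\cO(s^{-\infty})$. We write $A\in\fL$ if $A$ is in addition localized.
\end{defn}

\begin{lem}[Properties of the probes]\label{lem:probes}
Locally uniformly in $\theta\in\R$, the following holds.
\begin{enumerate}
\item The remote fields are uniformly $\cO(1)$, and $\sigma^\theta(a^\pm)\in\fT$.
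\item $\sigma^\theta(T)\in\fL$.
\item If $K$ is large enough, then $\int_\Lambda\Theta_z(T^*T)\,\dd z\ge q_0$ for some $q_0>0$ independent of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We treat $b=b^+_{s,z}$. For $b^-_{s,z}$ one reverses the sign of all times. We have $b=\alpha_{\ell-s}(\tilde g)$ with $\tilde g=g^+_s(\cdot-z)$. For $-s/2\le t\le2\ell$, the operator $a(V_y\tilde g_t)$ is concentrated on $z+(t+s)\cG^+$. Since $t+s\ge(|t|+s)/3$, this set lies in $\{r\le|x|\le36r\}$ with $r=K(|t|+s)/12$. Lemma~\ref{lem:prop}(d) gives $J_t(\tilde g)=\cO((|t|+s)^{-\infty})$. Hence, by \eqref{eq:eom},
\begin{equation}\label{eq:remote}
b=a_t(\tilde g)+\cO(s^{-\infty})\qquad\text{for }|t|\le s/2 .
\end{equation}
As $a_0(\tilde g)$ commutes with $w$, this shows $b=\cO(1)$.

By \eqref{eq:eom} and \eqref{eq:analytic}, $\sigma^\theta(a^\pm)=a(g)+\int_{-2\ell}^{2\ell}\chi(t)J_t(g)\,\dd t$ with $g=e^{\beta\theta h}g^\pm$ and bounded $\chi$. As before, $J_t(g)=\cO(t^{-\infty})$. So $\sigma^\theta(a^\pm)=\cO(1)$, and the times $|t|\ge s/2$ contribute $\cO(s^{-\infty})$ to its anticommutators with $b$ and $b^*$. In the remaining terms we use \eqref{eq:remote}. The only non-zero anticommutators at equal times are $\langle\tilde g,g\rangle$ and $\tau_t(\langle V_y\tilde g_t,g_t\rangle)$ and their adjoints. These are $\cO(s^{-\infty})$ by \eqref{eq:packet} and Lemma~\ref{lem:prop}(d).

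(b) By (a) and the Leibniz rule, $T\in\fT$. Since $\langle g^+,g^-\rangle=0$, formula \eqref{eq:born} gives $T=T_1+T_2$ with
\[
T_1=-i\int\chi(s)\tau_s(B_s)\,\dd s,\qquad T_2=-\iint\chi(s,s')\{J_s(g^+),J_{s'}(g^-)^*\}\,\dd s\,\dd s' .
\]
Here $B_s\coloneqq\langle g_s^+,V_yg_s^-\rangle$. The weights are bounded by $1$ and supported in $|s|,|s'|\le2\ell$, and $\chi(s)=1$ for $|s|\le\ell/2$. Because $e\perp k_0$,
\[
\dist(s\cG^+,s'\cG^-)\ge\tfrac14\big(K|s-s'|+|k_0||s|\big)\ge8c|s-s'|.
\]
For $s=s'$, this and \eqref{eq:packet} give $\|w^mB_sw^m\|=O(s^{-\infty})$. In $T_2$, the two field operators are concentrated on $s\cG^+$ and $s'\cG^-$ and are separated by $e^{\pm i(s-s')H}$. Lemma~\ref{lem:prop}(b) thus provides a factor $O((|s|+|s'|)^{-\infty})$. By Lemma~\ref{lem:prop}(c), the outer weights $w^m$ cost only powers of $\jb s$ and $\jb{s'}$. Hence $T$ is localized. By \eqref{eq:analytic} the same argument applies to $\sigma^\theta(T)$.

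(c) In this part, constants do not depend on $K$. By Lemma~\ref{lem:prop}(d), each of the operators $A=J_s(g^\pm),J_s(g^\pm)^*,\tau_s(B_s)$ obeys
\[
\|w^{-m'}Aw^m\|\le C\jb{Ks}^{2m-m'}.
\]
The choices $(m',m)=(14,6)$ and $(6,2)$ give $\|w^{-14}T_2w^2\|\le CK^{-2}$.

By Galilean invariance, $B_s=\phi(s,y-sKe)$, where $\phi$ is a Schwartz function on $\R^4$ which does not depend on $K$. The difference $A_s\coloneqq\tau_s(B_s)-\phi(0,y-sKe)$ satisfies $\|A_s\|\le C|s|$ by Lemma~\ref{lem:prop}(a). It also satisfies $\|w^{-14}A_sw^4\|\le C\jb{Ks}^{-6}$. By \eqref{eq:interp}, $\|w^{-14}A_sw^2\|\le C|s|^{1/2}\jb{Ks}^{-3}$. Integrating over $s$ we find
\[
\big\|w^{-14}\big(T+iK^{-1}\Phi_L(y)\big)w^2\big\|\le CK^{-3/2},
\]
where $\Phi_L(y)$ converges pointwise to $\Phi(y)\coloneqq\int_\R\phi(0,y-ue)\,\dd u$ as $L\to\infty$. The function $\Phi$ is not zero, since
\[
\int_{e^\perp}e^{ik_0\cdot y}\Phi(y)\,\dd y=\int_{\R^3}e^{ik_0\cdot y}\phi(0,y)\,\dd y=\hat V(k_0)\|g^0\|^2,\qquad\hat V(k)=\int e^{-ik\cdot x}V(x)\,\dd x .
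\]
For a unit vector $\Psi$, the triangle inequality in $L^2(\dd z)$ now gives
\[
\Big(\int\|\Theta_z(T)\Psi\|^2\dd z\Big)^{1/2}\ge\Big(\int\|\Theta_z(w^{-14}T)\Psi\|^2\dd z\Big)^{1/2}\ge\frac{\|w^{-14}\Phi_L\|_{L^2(\Lambda)}-CK^{-1/2}}{K}.
\]
The claim follows from Fatou's lemma.
\end{proof}

\begin{lem}[Stability of the classes]\label{lem:closure}\leavevmode
\begin{enumerate}
\item $\fT$ is closed under products and adjoints, and $\fL$ is an ideal in $\fT$. Both are preserved by $\tau_t$, with constants that grow polynomially in $t$.
\item Let $S\in\fL$ be even. Then $\|w^m[b,S]w^m\|=O(s^{-\infty})$ for remote fields $b$. If $|F(z)|\le\jb z$, then $\int F(z)\Theta_z(S)\,\dd z\in\fT$. If $|F|\le1$, this operator is bounded uniformly in $L$.
\item If $Q=\int\Theta_z(S)\,\dd z$ with $S$ as in (b) and $\|Q^{-1}\|\le C$, then $Q^{-1}\in\fT$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first sentence follows from the Leibniz rule. For the second we use Lemma~\ref{lem:prop}(c) and fix a small $\eta>0$. If $|t|\le\eta s$, then $\tau_{-t}(b^\pm_{s,z})=b^\pm_{s\pm t,z}$ is remote for a slightly larger $\kappa$. If $|t|\ge\eta s$, the bound $\cO(1)$ on remote fields suffices, because $1\le C\jb t^N\jb s^{-N}$.

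(b) The norms $\|w^m[b,S]w^j\|$ are bounded for every $j$, so the first claim follows from \eqref{eq:interp}. Next, $\jb y\le\jb z\jb{y-z}$, $\jb z\le\jb y\jb{y-z}$ and $\int\Theta_z(w^{-4})\,\dd z\le C$. By the Cauchy--Schwarz inequality, any operators $S_z$ and $m,m'\ge0$ therefore satisfy
\begin{equation}\label{eq:CS}
\Big\|w^m\int\Theta_z(S_z)\,\dd z\,w^{-m'}\Big\|\le C\sup_z\jb z^{m-m'}\|w^{m+2}S_zw^{m'+2}\|.
\end{equation}
This gives the boundedness claim and the property $\cO(1)$. To estimate the commutator with $b^\pm_{s,z'}$, split the integral at $|z|=\eta s$. The outer part is itself $\cO(s^{-\infty})$ by \eqref{eq:CS}. In the inner part, $[b^\pm_{s,z'},\Theta_zS]=\Theta_z[b^\pm_{s,z'-z},S]$, and we apply \eqref{eq:CS} and the first claim with a slightly larger $\kappa$.

(c) We have $|\jb y^m-\jb z^m|\le m\jb z^{m-1}\jb{y-z}^m$. So \eqref{eq:CS} shows that $[w^m,Q]w^{1-m}$ is uniformly bounded. The identity $[w^m,Q^{-1}]=-Q^{-1}[w^m,Q]Q^{-1}$ and induction on $m$ give $\|Q^{-1}\|_{m,m}\le C_m$. Finally, $[b,Q^{-1}]=-Q^{-1}[b,Q]Q^{-1}$.
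\end{proof}

\paragraph*{Decomposition of the displacement}
Fix a coordinate $j$, and let $\xi$ be $2\pi/L$ times the $j$-th unit vector.

\begin{defn}
An \emph{increment} is an operator
\[
d=\int_\Lambda e^{i\xi\cdot z}\,\Theta_z\big(\delta(b;G)\big)\,\dd z,\qquad b\in\{a^\pm,(a^\pm)^*\},
\]
where $G$ is odd and $\sigma^\theta(G)\in\fL$ uniformly for $|\theta|\le1$. It is \emph{outgoing} for the sign $+$ and \emph{incoming} for the sign $-$.
\end{defn}

Increments are bounded uniformly in $L$ by Lemma~\ref{lem:closure}.

\begin{prop}[Forward-backward decomposition]\label{prop:dec}
Let $K$ be large. There are a Gaussian density $\psi$ and increments $d_{i,r}$, with constants that grow polynomially in $r\in\R$, such that for $0\le t\le L^{1/5}$
\[
\Big\|e^{i\xi\cdot y}D_{t,j}-\sum_{i=1}^8\int\dd r\,\psi(r)\int_0^t\tau_{s+r}(d_{i,r})\,\dd s\Big\|\le C .
\]
\end{prop}

\begin{proof}
Put
\[
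S\coloneqq\int\psi(r)\tau_r(T^*T)\,\dd r,\qquad Q\coloneqq\int\Theta_z(S)\,\dd z,\qquad Q_\xi\coloneqq\int e^{i\xi\cdot z}\Theta_z(S)\,\dd z .
\]
Then $\sigma^\theta(S)\in\fL$, and $Q\ge q_0$ by Lemma~\ref{lem:probes}(c). Moreover $\|\sigma^\theta(Q)-Q\|\le C\|\psi(\cdot-i\beta\theta)-\psi\|_{L^1}$. We take $\psi$ so wide that this is at most $q_0/2$ for $|\theta|\le2$. Then $Q^{-1}$ is analytic in that strip, and $\sigma^\theta(Q^{-1})\in\fT$. Define
\[
W\coloneqq Q^{-1}Q_\xi,\qquad\mathcal E\coloneqq\frac{1-W}{|\xi|}=Q^{-1}\int\frac{1-e^{i\xi\cdot z}}{|\xi|}\,\Theta_z(S)\,\dd z .
\]
By Lemma~\ref{lem:closure}, $\sigma^\theta(\mathcal E)\in\fT$ for $|\theta|\le2$.

The operator $W$ is our substitute for $e^{i\xi\cdot y}$. Indeed, \eqref{eq:CS} gives
\[
\sigma^\theta(W)-e^{i\xi\cdot y}=\sigma^\theta(Q^{-1})\int\Theta_z(\sigma^\theta S)\,(e^{i\xi\cdot z}-e^{i\xi\cdot y})\,\dd z=O(|\xi|).
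\]
From $[H,e^{i\xi\cdot y}]=e^{i\xi\cdot y}(E(p+\xi)-E(p))$ we obtain
\[
\tau_t(e^{i\xi\cdot y})-e^{i\xi\cdot y}=i|\xi|e^{i\xi\cdot y}D_{t,j}+O(|\xi|^2\jb t^2).
\]
Cauchy's theorem on the rectangle with corners $0$ and $t+i\beta$ now yields
\begin{equation}\label{eq:cauchy}
\int_0^t\tau_s(\sigma W-W)\,\dd s=i\beta\int_0^1(\tau_t\sigma^\theta W-\sigma^\theta W)\,\dd\theta=-\beta|\xi|e^{i\xi\cdot y}D_{t,j}+O(|\xi|).
\end{equation}

It remains to decompose $\sigma W-W$. Note that $\Theta_z(W)=e^{-i\xi\cdot z}W$, so that $e^{i\xi\cdot z}-W=|\xi|e^{i\xi\cdot z}\Theta_z(\mathcal E)$. For every bounded periodic $X$ it follows that
\begin{align*}
\omega\big(X(\sigma W-W)\big)=\omega([W,X])&=\omega\big(Q^{-1}[Q_\xi,X]-Q^{-1}[Q,X]W\big)\\
&=|\xi|\int e^{i\xi\cdot z}\,\omega\big(Q^{-1}[\Theta_zS,X]\,\Theta_z\mathcal E\big)\,\dd z .
\end{align*}
By the Leibniz rule, $[T^*T,\,\cdot\,]=\sum_{i=1}^8F_i[b_i,\,\cdot\,]F_i'$ with $b_i\in\{a^\pm,(a^\pm)^*\}$. Here $F_i$ and $F_i'$ are polynomials in these fields, and one of them contains a factor $T$ or $T^*$. We apply \eqref{eq:kms}. Since $X$ is arbitrary and $\omega$ is faithful,
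\[
\sigma W-W=-\beta|\xi|\sum_i\int\psi(r)\tau_r(d_{i,r})\,\dd r,
\]
where $d_{i,r}$ is formed with $b_i$ and
\[
G=-\beta^{-1}F_i'\,\tau_{-r}\big(\mathcal E\sigma(Q^{-1})\big)\,\sigma(F_i).
\]
For $|\theta|\le1$, all factors of $\sigma^\theta(G)$ belong to $\fT$, and one belongs to $\fL$. So $d_{i,r}$ is an increment, and \eqref{eq:cauchy} completes the proof.
\end{proof}

\begin{prop}[Almost orthogonality]\label{prop:orth}
Let $n,\Gamma\ge1$ and $K\ge1000\,n\Gamma c$. Let $A_i=\int e^{\pm i\xi\cdot z}\Theta_z(S_i)\,\dd z$ with even $S_i\in\fL$, and $X=\tau_{s_1}(A_1)\cdots\tau_{s_n}(A_n)$. If $d$ is outgoing and $1\le s\le s_i\le\min(\Gamma s,L^{1/5})$ for all $i$, then
\[
\omega(Xd)=O(s^{-\infty}).
\]
The same holds for incoming $d$ if the condition is imposed on $-s_i$.
\end{prop}

\begin{proof}
We treat $b=a^+$, the other cases being analogous. Translations multiply $X$ by a phase. So \eqref{eq:kms} and \eqref{eq:mass} give
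\[
|\omega(Xd)|\le L^3|\omega([b,X]G)|\le C\|w^2[b,X]Gw^2\|.
\]
The norm $\|w^4[b,X]Gw^2\|$ grows at most polynomially in $s$, and $G$ is localized. By \eqref{eq:interp} it therefore suffices to prove $[b,X]1_{cs}\approx0$. Here $1_R$ is the indicator function of $|y|\le R$, and $\approx$ denotes equality up to $O(s^{-\infty})$.

Let $R\le Ks/50$. By Lemma~\ref{lem:prop}(b), each of $e^{\pm is_iH}$ increases the radius $R$ by at most $8c\Gamma s$, up to $O(s^{-\infty})$. By \eqref{eq:CS}, $A_i$ increases it by at most $c\Gamma s$ in the same sense. Thus
\begin{equation}\label{eq:spread}
\tau_{s_i}(A_i)1_R\approx1_{R+17c\Gamma s}\,\tau_{s_i}(A_i)1_R .
\end{equation}
We claim that also
\begin{equation}\label{eq:comm}
[b,\tau_{s_i}(A_i)]1_R\approx0 .
\end{equation}
By Lemma~\ref{lem:prop}(b), this follows from $[b^+_{s_i,0},A_i]1_{R'}\approx0$ for $R'=Ks/30$. Split the integral defining $A_i$ at $|z|=Ks/15$. The commutator with the inner part is negligible by Lemma~\ref{lem:closure}(b). The outer part $A'$ satisfies $A'1_{R'}\approx0$. Moreover, with $\tilde g=g^+_{s_i}$, Lemma~\ref{lem:prop}(b) and \eqref{eq:packet} give $J_t(\tilde g)1_{R'}=O((t+s)^{-\infty})$ for $0\le t\le2\ell$. Hence $b^+_{s_i,0}1_{R'}\approx a(\tilde g)1_{R'}=1_{R'}a(\tilde g)$, and so $A'b^+_{s_i,0}1_{R'}\approx0$. This proves \eqref{eq:comm}.

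Since $cs+17nc\Gamma s\le Ks/50$, the Leibniz rule together with \eqref{eq:spread} and \eqref{eq:comm} gives $[b,X]1_{cs}\approx0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $t\le1$ the claim follows from $\|D_{t,j}\|\le ct$. Let $t\ge1$, and take $K\ge1000c$ large enough for Lemma~\ref{lem:probes}(c). For an increment $d$ put $I_t\coloneqq\int_0^t\tau_s(d)\,\dd s$. The function $|\omega(\tau_s(d^*)d)|$ is even in $s$. By Proposition~\ref{prop:orth} with $n=\Gamma=1$, it is $O(s^{-\infty})$. Hence $\|I_t\|_\omega^2\le Ct$. For $d=d_{i,r}$ the constant is polynomial in $r$. Proposition~\ref{prop:dec} thus gives
\[
\|D_{t,j}\|_\omega=\|e^{i\xi\cdot y}D_{t,j}\|_\omega\le C\sqrt t .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

\paragraph*{Higher moments of the displacement}
The next proof is an elementary form of the argument behind the non-commutative martingale inequalities \cite{PX}.

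\begin{prop}\label{prop:moments}
Let $\nu>1/2$ and $2\le q<\infty$. For $L$ large and $1\le t\le L^{1/5}$ we have $\|D_{t,j}\rho^{1/q}\|_q\le Ct^\nu$.
\end{prop}

\begin{proof}
By H\"older's inequality we may assume that $q\ge4$ is an even integer. By Proposition~\ref{prop:dec} it suffices to bound $\varsigma(t)\coloneqq\|I_t\rho^{1/q}\|_q$, with $I_t$ as above, polynomially in the constants of $d$. Let $d$ be outgoing; for incoming $d$ one reverses the order of the blocks below.

Fix an integer $n$, take $K\ge2000\,qnc$, and let $1\le t\le L^{1/5}/2n$. Put
\[
x_i\coloneqq\tau_{2it}(I_t)\rho^{1/q},\qquad z_i\coloneqq\sum_{i<i'<n}x_{i'},
\]
where $2it$ denotes the real time $2\cdot i\cdot t$ for the integer index $i$. We expand $\|x_i+z_i\|_q^q$. The terms linear in $x_i$ add up to $q\operatorname{Re}\Tr\big(x_iz_i^*(z_iz_i^*)^{q/2-1}\big)$. Collect all powers of $\rho$ in one place by means of $\sigma^{-\theta}$ with $0\le\theta<1$. The trace then becomes an integral over $q$ times of terms $\omega(Xd)$ as in Proposition~\ref{prop:orth}, with $s=t$ and $\Gamma=2n$. So the linear terms are bounded by a constant $B^q$ independent of $t$. H\"older's inequality for the other terms gives
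\[
\|x_i+z_i\|_q^q\le\|z_i\|_q^q+B^q+C_q\big(\varsigma(t)^2\|z_i\|_q^{q-2}+\varsigma(t)^q\big).
\]
Hence $\|x_i+z_i\|_q^2\le\|z_i\|_q^2+C_q(\varsigma(t)+B)^2$, where $C_q\ge1$ depends on $q$ only. Summing over $i$, separately for the even and the odd blocks, we obtain
\[
\varsigma(2nt)\le2\sqrt{C_qn}\,\big(\varsigma(t)+B\big).
\]
Choose first $n$ with $2\sqrt{C_qn}\le(2n)^\nu/2$, and then $K$. Iteration gives $\varsigma(t)\le C(\|d\|+B)t^\nu$.
\end{proof}

Positions at different times do not commute, so we also need their commutators. For a fixed coordinate $j$ let
\[
\cD_n(t)\coloneqq\ad_{\bar y_j(0)}^{\,n-1}\big(\bar y_j(t)-\bar y_j(0)\big).
\]
A \emph{word of weight $n$ and span $r$} is a product of operators $\tau_s\cD_{n_i}(s'-s)$ with $\sum n_i=n$, where all times $s,s'$ belong to a set of diameter at most $r$. We will use the rule
\begin{equation}\label{eq:ad}
\ad_{\bar y_j(s')}=\ad_{\bar y_j(s)}+\big[\tau_s\cD_1(s'-s),\,\cdot\,\big].
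\end{equation}
Since all derivatives of $v$ are bounded, we also have
\begin{equation}\label{eq:adpoly}
\|\ad_{y_j}^n(e^{irH})\|\le C_n\jb r^n .
\end{equation}

\begin{lem}\label{lem:words}
Let $\nu>1/2$, $2\le q<\infty$ and $\theta\in\R$. For $L$ large, every word $A$ of weight $n$ and span $r\le L^{1/5}$ satisfies $\|\sigma^\theta(A)\rho^{1/q}\|_q\le C\jb r^{\nu n}$.
\end{lem}

\begin{proof}
Bounds of this kind, taken for all $q$ and $\theta$, multiply, because
\[
\|AB\rho^{1/q}\|_q\le\|A\rho^{1/2q}\|_{2q}\,\|\sigma^{-1/2q}(B)\rho^{1/2q}\|_{2q}.
\]
So it suffices to treat $A=\cD_n(t)$, which we do by induction on $n$. For $n=1$ we have $\sigma^\theta\cD_1(t)=\int\varphi(r-i\beta\theta)\tau_r(D_{t,j})\,\dd r$, and Proposition~\ref{prop:moments} applies. For $n\ge2$ and $|t|\le2$ the claim follows from \eqref{eq:adpoly}. By \eqref{eq:ad}, the difference $\cD_n(2t)-\cD_n(t)-\tau_t\cD_n(t)$ is a linear combination of words of weight $n$ with at least two factors. By induction, the norm $\varsigma(t)$ in question thus obeys $\varsigma(2t)\le2\varsigma(t)+C\jb t^{\nu n}$. As $\nu n>1$, this implies the claim.
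\end{proof}

\paragraph*{Proof of the main theorem}
Fix $t\ge1$ and a unit vector $\nn$, and let $L$ be large. For $k\in(2\pi/L)\Z^3$ we write $a_s(k)$, $J_s(k)$, $\alpha_s(k)$, $\cJ_s(k)$ for the fields of the plane wave $e_k=L^{-3/2}e^{ik\cdot x}$. Put
\[
h_k\coloneqq\tfrac12k^2-\mu,\qquad f_k\coloneqq\frac1{1+e^{\beta h_k}},\qquad\gamma_k\coloneqq(\nn\cdot k)f_k,\qquad\Delta(k)\coloneqq\alpha_t(k)-\alpha_0(k).
\]
We use two smoothed versions of $\nn\cdot D_t$, namely
\[
X_0\coloneqq\nn\cdot\big(\bar y(t)-\bar y(0)\big),\qquad X\coloneqq\sigma^{-1/2}(X_0)=Y_t-Y_0,\qquad Y_s\coloneqq\nn\cdot\bar y(s-i\beta/2).
\]
Both are integrals of time translates of $\nn\cdot D_t$. Hence $\|X_0\|_\omega+\|X^*\|_\omega\le C\|\nn\cdot D_t\|_\omega$. Finally, let $\gamma=\sum_{u\in2^{\Z}}\gamma^u$ be a smooth dyadic decomposition, with $\gamma^u$ supported in $u/2\le|k|\le2u$, and define
\[
\Pi_s\coloneqq\sum_k\gamma_k\,\omega\big([\alpha_0(k),X]\,\alpha_s(k)^*\big),\qquad\Xi_u\coloneqq\sum_k\gamma^u_k\,\delta\big(\alpha_0(k);\Delta(k)^*\big).
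\]
The theorem follows from three estimates, which are proved in the rest of this section.

\begin{lem}[Sum rule]\label{lem:sum}
$|\Pi_0-t/\beta|\le C\sqrt t\,\log(2+t)$.
\end{lem}

\begin{lem}[Interference term]\label{lem:inout}
$|\Pi_t|\le Ct^{2/3}$.
\end{lem}

\begin{prop}[Variance of the scattered momentum]\label{prop:var}
$\limsup_{L\to\infty}\sum_u\|\Xi_u\|_\omega\le C\sqrt t$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By \eqref{eq:kms}, $\Pi_t-\Pi_0=\sum_u\omega(X\Xi_u)$. The two lemmas and the Cauchy--Schwarz inequality give
\[
\frac t\beta\le Ct^{2/3}+C\|\nn\cdot D_t\|_\omega\sum_u\|\Xi_u\|_\omega .
\]
For large $t$, Proposition~\ref{prop:var} implies $\liminf_L\|\nn\cdot D_t\|_\omega\ge\sqrt t/C$.
\end{proof}

\paragraph*{Proofs of the two lemmas}
Conjugation by $e^{ik\cdot y}$, $k\in\R^3$, preserves $\Tr$ and replaces $E(p)$ by $E(p+k)$. Differentiating at $k=0$ gives
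\begin{equation}\label{eq:kubo}
\omega\big(i[B,y]\big)=\beta\int_0^1\Tr\big(B\rho^\theta v\rho^{1-\theta}\big)\,\dd\theta
\end{equation}
whenever $B$ is periodic and $B$ and $[B,y]$ are bounded.

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
The operator $P$ commutes with $H$ and $v$, and $\omega(|P|)<\infty$. Apply \eqref{eq:kubo} to bounded functions of $\nn\cdot P$ which approximate the identity function. This gives $\beta\,\omega((\nn\cdot v)(\nn\cdot P))=1$, and hence $\omega(X\,\nn\cdot P)=t/\beta$.

Let $\tilde\gamma_k\coloneqq e^{\beta h_k}\gamma_k=\nn\cdot k-\gamma_k$. Using $\sum_k\gamma_k=0$, \eqref{eq:kms} and \eqref{eq:analytic}, and omitting the argument $k$, we have
\[
\nn\cdot P=\nn\cdot p+\sum_k\big(\tilde\gamma\,a_0^*a_0-\gamma\,a_0a_0^*\big),\qquad\Pi_0=\sum_k\omega\big(X(\tilde\gamma\,\alpha_0^*\alpha_{i\beta}-\gamma\,\alpha_0\alpha_0^*)\big).
\]
Thus $t/\beta-\Pi_0=\Tr(\rho^{1/2}X_0\rho^{1/2}A)$, where $A-\nn\cdot p$ is an integral over $s,s'$, against a complex Gaussian of total mass one, of
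\begin{equation}\label{eq:A}
\sum_k\tilde\gamma\,(a_0^*a_0-a_s^*a_{s'})\qquad\text{and of}\qquad-\sum_k\gamma\,(a_0a_0^*-a_sa_{s'}^*).
\end{equation}
Write $X_0=(X_++1)-(X_-+1)$ with the positive and negative parts $X_\pm$ of $X_0$. Then $\rho^{1/2}X_0\rho^{1/2}$ is a combination of two density matrices $\rho'\le(1+ct)\rho$. The coefficients are at most $1+\|X_0\|_\omega\le C\sqrt t$ in modulus, by Theorem~\ref{thm:upper}. So it suffices to show $|\Tr\rho'A|\le C\log(2+t)$.

Let $\mathsf n$ and $\mathcal N$ be the operators of Lemma~\ref{lem:entropy}. That lemma gives $\Tr\rho'\tau_r(\mathcal N)\le C\log(2+t)$ for all $r$, which takes care of $\nn\cdot p$. Applying \eqref{eq:eom} twice, we write the sums in \eqref{eq:A} as integrals over $|r|,|r'|\le|s|+|s'|$ of
\[
\sum_k\tilde\gamma\,a_r^*J_r=\tau_r\big(\dd\Gamma(\tilde\gamma V_y)\big),\quad\sum_k\gamma\,J_ra_r^*=-\tau_r\big(\dd\Gamma(\gamma V_y)\big),\quad\sum_k\tilde\gamma\,J_r^*J_{r'},\quad\sum_k\gamma\,J_rJ_{r'}^*
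\]
and their adjoints. Here $\dd\Gamma$ denotes second quantization, and $\gamma,\tilde\gamma$ act as Fourier multipliers. Since $\gamma$ and $V$ are Schwartz functions, the quadratic forms of $\tilde\gamma V$, $\gamma V$ and $V|\tilde\gamma|V$ are bounded in modulus by that of $C\mathsf n$. This bounds the expectations of the first two operators by $C\log(2+t)$, and by the Cauchy--Schwarz inequality also that of the third. The fourth is bounded in norm, because $\|J_r(k)\|\le CL^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inout}]
Let $G_s(k)$ stand for $\cJ_s(k)$ or for $[\alpha_s(k),\nn\cdot\bar y(s\pm i\beta/2)]$, and let $B'\coloneqq\sum_k\gamma_kG_s(k)\alpha_{s'}(k)^*$. We first show that, for invariant $Z$ and uniformly in $s,s'\in\R$,
\begin{equation}\label{eq:local}
|\omega(B'Z)|\le C\|Z\|_\omega,\qquad|\omega(B'^*Z)|\le C\|\sigma(Z^*)\|_\omega .
\end{equation}
The second bound follows from the first, since $|\omega(B'^*Z)|=|\omega(B'\sigma(Z^*))|$. For the first we may take $s=0$. Let $\hat g=(\nn\cdot k)f^{3/4}$ and $\hat g'=f^{1/4}$. Then $B'=\int\Theta_z(G_0(g)\alpha_{s'}(g')^*)\,\dd z$, so that
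\[
|\omega(B'Z)|\le CL^3\big\|Z\rho^{1/2}\,\sigma^{1/2}(G_0(g))\,\rho^{1/2}\big\|_1 .
\]
By \eqref{eq:mass} it is enough to see that $\sigma^{1/2}(G_0(g))$ is localized. The function $g''\coloneqq e^{\beta h/2}g$ is a Schwartz function. So $J_r(g'')$ is localized, with constants polynomial in $r$. By Lemma~\ref{lem:prop}(a) and (c), the same holds for
\[
[a_r(g''),y(r')]=-i\int_{r'}^r\big[J_{r''}(g''),\,y(r')-y(r'')\big]\,\dd r'' .
\]
Integration against the Gaussians proves \eqref{eq:local}.

Now we use the identity
\[
[\alpha_0,X]\alpha_t^*=[\alpha_t,Y_t]\alpha_t^*-[\alpha_0,Y_0]\alpha_t^*+\Delta[\alpha_t^*,Y_t]-[\Delta\alpha_t^*,Y_t].
\]
By \eqref{eq:local} with $Z=1$, the first three terms contribute $O(1)$ to $\Pi_t$. For the last one put $B\coloneqq\sum_k\gamma\,\Delta\alpha_t^*$. By \eqref{eq:kubo}, $\omega(i[B,Y_t])=\omega(BU(t))$, where $U\coloneqq\beta\int_0^1\sigma^\theta(\partial_sY_s|_{s=0})\,\dd\theta$. The operator $U$ is a smoothed version of $\beta\,\nn\cdot v$. It is invariant, bounded and analytic.

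We have $\partial_s\omega(BU(s))=-\omega(\dot BU(s))$ with
\[
\dot B\coloneqq\partial_s\tau_s(B)\big|_{s=0}=\sum_k\gamma\big(-i(\cJ_t-\cJ_0)\alpha_t^*+i\Delta\cJ_t^*\big).
\]
So this derivative is bounded, by \eqref{eq:local}. Moreover $B=-i\int_0^t\sum_k\gamma\,\cJ_s\alpha_t^*\,\dd s$. For $1\le r\le t$, \eqref{eq:local} and Theorem~\ref{thm:upper} therefore give
\[
|\omega(BU(t))|\le Cr+\frac1r\Big|\omega\Big(B\int_t^{t+r}U(s)\,\dd s\Big)\Big|\le Cr+\frac{Ct}{\sqrt r}.
\]
We choose $r=t^{2/3}$.
\end{proof}

\paragraph*{Control of recollisions}
The operator $\Xi_u$ is an anticipating version of a fermionic stochastic integral \cite{BSW}. Formula \eqref{eq:iso} below is the analogue of the Skorokhod isometry, and its last term describes recollisions.

\begin{proof}[Proof of Proposition~\ref{prop:var}]
\emph{Step 1: the isometry.} By \eqref{eq:kms}, $\|\Xi_u\|_\omega^2=\sum_k\gamma_k^u\,\omega([\alpha_0(k),\Xi_u^*]\Delta(k)^*)$, where
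\[
\Xi_u^*=\sum_l\gamma^u_l\big(\sigma^{-1}(\alpha_0(l)^*)\Delta(l)-\Delta(l)\alpha_0(l)^*\big),\qquad\sigma^{-1}(\alpha_0(l)^*)=e^{\beta h_l}\alpha_{i\beta}(l)^* .
\]
We use $[A,BC]=\{A,B\}C-B\{A,C\}$ and $\omega(\sigma^{-1}(A)B)=\omega(BA)$ to obtain
\begin{multline}\label{eq:iso}
\|\Xi_u\|_\omega^2=\sum_{k,l}\gamma_k^u\gamma_l^u\,\omega\Big(e^{\beta h_l}\{\alpha_0(k),\alpha_{i\beta}(l)^*\}\Delta(l)\Delta(k)^*\\
+\Delta(l)\{\alpha_0(k),\alpha_0(l)^*\}\Delta(k)^*-\cK_{kl}\cK_{lk}^*\Big).
\end{multline}
Here $\cK_{kl}\coloneqq\{\alpha_0(k),\Delta(l)\}$. By \eqref{eq:analytic}, $\Delta=-i\int_0^t\cJ_s\,\dd s$ and
\begin{equation}\label{eq:K}
\cK_{kl}=-i\int_0^t\{\alpha_s(k),\cJ_s(l)\}\,\dd s+\iint_{0\le s_1\le s_2\le t}\{\cJ_{s_1}(k),\cJ_{s_2}(l)\}\,\dd s_1\dd s_2 .
\end{equation}

\emph{Step 2: vertices.} A \emph{vertex} is one of the operators
\[
L^{3/2}\cJ_0(k),\qquad L^3\{\alpha_0(k),\cJ_0(l)\},\qquad L^3\big(\{\alpha_0(k),\alpha_\zeta(l)^*\}-\delta_{kl}\big),\quad\zeta\in\{0,i\beta\},
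\]
possibly with $k$ and $l$ exchanged, or its adjoint. Note that $\alpha_s(k)=e^{ish_k}\tau_s\alpha_0(k)$, and likewise for $\cJ_s(k)$. Thus \eqref{eq:iso} is a finite sum of integrals, over at most four times in $[0,t]$, of expressions
\begin{equation}\label{eq:terms}
L^{-6}\sum_{k,l}\gamma^u_k\gamma^u_l\,e^{\epsilon\beta h_l}e^{i(s_kh_k+s_lh_l)}F(k,l)\qquad\text{or}\qquad L^{-3}\sum_k(\gamma^u_k)^2e^{\epsilon\beta h_k}e^{is_kh_k}F(k),
\end{equation}
with $\epsilon\in\{0,1\}$. The second type comes from $\delta_{kl}$ and involves two times. The function $F$ is the expectation of a product of at most four time-translated vertices. The momentum $k$ occurs in exactly two of them, and $s_k$ is the difference of their times. The same holds for $l$.

Let $r$ be the diameter of the set of times of the vertices. In the second type $|s_k|=r$. In the first type we claim that
\begin{equation}\label{eq:long}
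\max(|s_k|,|s_l|)\ge r/2 .
\end{equation}
It suffices to see that the time intervals spanned by $k$ and by $l$ intersect. This is clear if some vertex carries both momenta. Otherwise the term comes from the double integrals in $\cK_{kl}\cK_{lk}^*$. By \eqref{eq:K}, $k$ precedes $l$ in the first factor and $l$ precedes $k$ in the second, so the intervals intersect again.

\emph{Step 3: regularity of $F$.} By \eqref{eq:eom} and \eqref{eq:born}, a vertex is a time integral, with Gaussian decay, of phases $e^{\pm irh_k}$, $e^{\pm irh_l}$ and at most two time translates of
\[
L^{3/2}a(V_ye_k)=e^{-ik\cdot y}\,a\big((Ve^{ik\cdot x})_y\big),\qquad L^3\langle e_k,V_ye_l\rangle=e^{-i(k-l)\cdot y}\,\hat V(k-l)
\]
or their adjoints. The right-hand sides define the vertices for all $k,l\in\R^3$. Apart from the exponentials, these expressions have bounded derivatives in the momenta and commute with $y$. The exponentials occur in $F$ with opposite signs, so that the product of the vertices remains periodic. We claim that, with $\nu\coloneqq3/5$ and for $|k|,|l|\le2u$,
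\begin{equation}\label{eq:deriv}
|\partial_{k_j}^NF|+|\partial_{l_j}^NF|\le C_Ne^{\beta u^2/16}\jb r^{\nu N}.
\end{equation}

Let $\cV$ and $\cV'$ be the vertices containing $k$, at the times $s$ and $s'$, and let $G$ be the product of the vertices between them. Define
\[
\nabla\cV\coloneqq\partial_{k_j}\cV\pm i\cV\bar y_j(s),\qquad\nabla\cV'\coloneqq\partial_{k_j}\cV'\mp i\bar y_j(s')\cV',
\]
with the upper signs if $\cV$ carries $e^{-ik\cdot y}$. Then
\[
\partial_{k_j}(\cV G\cV')=(\nabla\cV)G\cV'+\cV G(\nabla\cV')\mp i\cV\big(\bar y_j(s)G-G\bar y_j(s')\big)\cV' .
\]
We iterate this formula and use \eqref{eq:ad}. It follows that $\partial_{k_j}^NF$ is a finite linear combination of terms $\omega(A_1\cdots A_n)$. At most four of the factors are \emph{modified vertices}. By this we mean operators $\nabla^m\cV$, and iterated commutators of a vertex with $\bar y_j$ at the time of that vertex. The other factors are words of span $r$ and total weight at most $N$.

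In $\nabla\cV$, the position operator produced by the derivative can be commuted next to $\bar y_j(s)$, where the two combine into an integral of velocities. So \eqref{eq:adpoly} shows that modified vertices are bounded. By \eqref{eq:analytic}, $\sigma^\theta$ acts on a vertex by shifting the Gaussians and multiplying by $e^{\pm\beta\theta h_k}$ for each of its momenta. Hence every modified vertex $A$ satisfies
\[
\|\sigma^\theta(A)\|\le C\jb u^Ce^{4\beta|\theta|u^2}\qquad\text{for }|\theta|\le1 .
\]
For $q\ge n$, H\"older's inequality gives
\[
|\omega(A_1\cdots A_n)|\le\prod_{m=1}^n\big\|\sigma^{-(m-1)/q}(A_m)\rho^{1/q}\big\|_q .
\]
The non-periodic factors $e^{\pm ik\cdot y}$, $e^{\pm il\cdot y}$ do no harm here, because conjugation by them preserves $\|\cdot\|_q$. Taking $q=512n$ and applying Lemma~\ref{lem:words}, we obtain \eqref{eq:deriv} for $k$. The argument for $l$ is the same.

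\emph{Step 4: non-stationary phase.} The support of $\gamma^u$ contains at most $C(Lu)^3$ lattice points. On it, $|\gamma^u|\le Cue^{-\beta u^2/8}$ and $e^{\beta h}|\gamma^u|\le Cu$. So \eqref{eq:deriv} with $N=0$ gives $\|\Xi_u\|_\omega^2\le Ct^4u^5e^{-\beta u^2/32}$, uniformly in $L$. By dominated convergence we may therefore let $L\to\infty$ for each $u$ separately. By \eqref{eq:deriv} with $N=1$, the sums in \eqref{eq:terms} may then be replaced by integrals.

By \eqref{eq:long} we may suppose $|s_k|\ge r/2$, the other case being analogous. Split the support of $\gamma^u$ smoothly into pieces on each of which $|k_j|\ge u/4$ for some $j$, and integrate by parts $N$ times in $k_j$. For $u\le1$, each step gains a factor $C(ur)^{-1}(u^{-1}+\jb r^\nu)$. Since $\nu=3/5$, the two expressions in \eqref{eq:terms} are bounded by
\[
C_Nu^8\jb{ur^{2/5}}^{-N}\qquad\text{and}\qquad C_Nu^5\jb{ur^{2/5}}^{-N}.
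\]
The configurations of times with diameter at most $r$ have measure at most $Ct\jb r^3$ and $Ct\jb r$, respectively. Hence, for $u\le1$,
\[
\limsup_{L\to\infty}\|\Xi_u\|_\omega^2\le Ct\big(u^{8-15/2}+u^{5-5/2}\big)\le Ct\,u^{1/2}.
\]
For $u\ge1$ the same integration by parts bounds \eqref{eq:terms} by $C_Ne^{-\beta u^2/32}\jb r^{-2N/5}$, which gives $\limsup_L\|\Xi_u\|_\omega^2\le Cte^{-\beta u^2/32}$. The square roots of these bounds are summable over $u\in2^{\Z}$.
\end{proof}

\section{Proof of Corollary~\ref{cor}}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) By stationarity and two integrations by parts,
\[
\mathcal M_L(\eta)=\frac{\beta\eta^2}2\int_0^\infty e^{-\eta t}\,\omega\big((\nn\cdot D_t)^2\big)\,\dd t .
\]
The expectation lies between $0$ and $c^2t^2$. So Fatou's lemma applies in both directions, and the claim follows from Theorems~\ref{thm:upper} and~\ref{thm:lower}.

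(b) Let $\Pi$ be the spectral projection of $|D_t|^2$ for the interval $(R^2t,\infty)$. Theorem~\ref{thm:upper} gives $\omega(\Pi)\le C/R^2$. Monotonicity of the relative entropy under the measurement of $\Pi$ gives
\[
\omega^0(\Pi)\log\frac1{\omega(\Pi)}\le\log2+S(\omega^0|\omega).
\]
The right-hand side is bounded by Lemma~\ref{lem:entropy}.
\end{proof}

\appendix

\section{A priori estimates}\label{app}

We collect here two standard types of estimates, in a form which is uniform in the volume. The first uses exponential weights as in \cite{CT}.

\begin{proof}[Proof of Lemma~\ref{lem:prop}]
(a) Expand $F$ in a Fourier series, and use $E(p)e^{ik\cdot y}=e^{ik\cdot y}E(p+k)$ and Taylor's formula. This gives
\begin{align}
[E(p),F]&=-i\nabla F\cdot v-\sum_{j,j'}\int_0^1(1-u)\,\dd u\int(\partial_j\partial_{j'}F)(y+ux)\,e^{ix\cdot p}\,\mathsf m_{jj'}(\dd x),\label{eq:taylor}\\
[v_j,F]&=-i\sum_{j'}\int_0^1\dd u\int(\partial_{j'}F)(y+ux)\,e^{ix\cdot p}\,\mathsf m_{jj'}(\dd x).\nonumber
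\end{align}
The second formula extends to Lipschitz functions such as $w^m$. Both claims follow.

(b) We first show that
\begin{equation}\label{eq:cone}
\|1_\Omega\,e^{itH}1_{\Omega'}\|\le C_N\jb r^{-N}\qquad\text{if }\dist(\Omega,\Omega')\ge r\ge4c|t| .
\end{equation}
We may assume that $r$ is large depending on $N$. Put $\vartheta\coloneqq2N(\log r)/r$, and let $\phi$ be the function $\vartheta\min(\dist(\cdot,\Omega'),r)$, mollified on the scale $1/\vartheta$. The mollification changes it by at most $1$. Moreover $|\nabla\phi|\le\vartheta$, $|\nabla^2\phi|\le C\vartheta^2$ and
\[
|\phi(y+x)-\phi(y)|\le\vartheta\min(|x|,r)\le2N\log(3+|x|).
\]
So \eqref{eq:taylor} with $F=e^{-\phi}$ gives $\|e^\phi He^{-\phi}-H\|\le c\vartheta+C_N\vartheta^2\le2c\vartheta$. Hence $\|e^\phi e^{itH}e^{-\phi}\|\le e^{2c\vartheta|t|}$, and the left-hand side of \eqref{eq:cone} is at most $Ce^{-\vartheta r/2}=Cr^{-N}$. To obtain (b), apply \eqref{eq:cone} to the $r/4$-neighbourhoods of $\Omega$ and $\Omega'$.

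(c) By taking adjoints we may assume $m>0$. Let $\tilde w\coloneqq w+\jb{ct}$, and decompose into the shells $2^n\le\tilde w/\jb{ct}<2^{n+1}$. The block $(n,n')$ of $\tilde w^me^{itH}\tilde w^{-m}$ has norm at most $C2^{m(n-n')}$. For $n\ge n'+5$ it has norm at most $C2^{-n}$, by \eqref{eq:cone}. The Schur test shows that this operator is uniformly bounded. It remains to note that $w\le\tilde w\le2\jb{ct}w$.

(d) Let $B$ be concentrated on $\Omega$, and write
\[
w^m\tau_t(B)w^{-m'}=\big(w^me^{itH}w^{-m}\big)\big(w^mBw_\Omega^{m'}\big)\big(w_\Omega^{-m'}e^{-itH}w^{-m'}\big).
\]
The first two factors are bounded by $C\jb r^m$, by (c) and because $w\le36\jb rw_\Omega$. The third is bounded by $C\jb r^{-m'}$, by (b). The same applies to $B^*$.
\end{proof}

\begin{lem}[Local energy and entropy]\label{lem:entropy}
Let $\chi$ be the periodization of $(1+x^2)^{-2}$, let $\mathsf n\coloneqq\chi-\nabla\cdot\chi\nabla$, and let $\mathsf n_y$ be its translate by $y$. Put $\mathcal N\coloneqq|p|+\dd\Gamma(\mathsf n_y)$. Every density matrix $\rho'\le R\rho$ satisfies
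\[
\Tr\rho'\mathcal N\le C(1+\log R).
\]
Moreover, the relative entropy $S(\omega^0|\omega)$ is bounded uniformly in $L$.
\end{lem}

\begin{proof}
Let $Z_\epsilon\coloneqq\Tr e^{-\beta(H-\epsilon\mathcal N)}$, and let $Z^0$ be the partition function without interaction. We have $|\omega^0(\dd\Gamma(V_y))|\le C$. So the Peierls--Bogoliubov inequality gives $Z_0\ge Z^0/C$.

Let $\epsilon\ge0$ be small and $h'\coloneqq h+V-\epsilon\mathsf n$. By the Golden--Thompson inequality,
\[
Z_\epsilon\le\Big(\frac L{2\pi}\Big)^3\int e^{-\beta(E(p)-\epsilon|p|)}\,\dd p\ \det\big(1+e^{-\beta h'}\big).
\]
By convexity and $h-h'\le C\mathsf n$,
\[
\log\frac{\det(1+e^{-\beta h'})}{\det(1+e^{-\beta h})}\le\beta\tr\Big((h-h')\frac1{1+e^{\beta h'}}\Big)\le C\tr\big(\mathsf n\,e^{-\beta h'}\big).
\]
The operator $h'$ is uniformly elliptic, and its coefficients are smooth uniformly in $L$. By elliptic regularity, $e^{-\beta h'}\le C(h'+C)^{-4}\le C'(1-\Delta)^{-4}$. Since $\tr(\mathsf n(1-\Delta)^{-4})\le C$, we conclude that $Z_\epsilon\le CZ^0$.

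For small $\epsilon>0$, the Gibbs variational principle now gives
\[
\beta\epsilon\Tr\rho'\mathcal N\le S(\rho'|\rho)+\log(Z_\epsilon/Z_0)\le\log R+C .
\]
In the last step we used that the logarithm is operator monotone. Finally,
\[
S(\omega^0|\omega)=\beta\,\omega^0(\dd\Gamma(V_y))+\log(Z_0/Z^0)\le C .\qedhere
\]
\end{proof}

\end{document}
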